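# Full Replica Symmetry Breaking for the Negative Spherical Perceptron near the Satisfiability Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every negative margin, the Parisi measures of the spherical perceptron have full replica symmetry breaking (FRSB) when the density of constraints is close to its critical value. If the margin is also close to zero, their support is a single interval. For such margins it follows that a polynomial-time algorithm finds a solution at every density below the satisfiability threshold.

## 1. Introduction and main results

The spherical perceptron asks for a point of a high-dimensional sphere that lies in many random half-spaces. With a nonnegative margin the problem is convex and well understood. With a negative margin it is not convex, and Franz and Parisi [6] proposed it as a basic model of jamming. Their theory, developed in [7], rests on the prediction that the model is FRSB near its satisfiability threshold. In this paper we prove that the order parameter has this structure, and we draw an algorithmic consequence.

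### 1.1. Background: the spherical perceptron and Parisi measures

Fix $\kappa<0$ and $\alpha>0$. Let $M=\lfloor\alpha N\rfloor$, and let $g_1,\dots,g_M$ be independent standard Gaussian vectors in $\mathbb R^N$. The set of solutions is
$$\Sigma_N(\kappa)=\{\sigma\in\mathbb R^N:\ |\sigma|^2=N,\ \ g_i\cdot\sigma\ge\kappa\sqrt N\ \text{ for all } i\le M\}.$$

The replica method expresses the exponential order of its volume by a variational formula [10, 7, 5]. Let $Z$ be a standard Gaussian variable and $\mathcal N(x)=\mathbb P(Z\ge x)$. Let $\mathcal M_Q$ be the set of probability measures on $[0,Q]$, and let $\mathcal M=\bigcup_{Q<1}\mathcal M_Q$. For $\mu\in\mathcal M$, write $\underline q$ and $\bar q$ for the smallest and largest points of its support, and set
$$m(t)=\mu([0,t]),\qquad \lambda(t)=\int_t^1m(s)\,ds.$$
Let $\Phi_\mu$ solve the Parisi PDE
$$\partial_t\Phi_\mu+\tfrac12\big(\partial_x^2\Phi_\mu+m(t)(\partial_x\Phi_\mu)^2\big)=0,\qquad \Phi_\mu(t,x)=\log\mathcal N\Big(\frac{x}{\sqrt{1-t}}\Big)\ \text{ for }\bar q\le t<1. \tag{1}$$
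The Parisi functional is
$$\mathcal P(\mu)=\alpha\Phi_\mu(0,\kappa)+S(\mu),\qquad S(\mu)=\frac12\int_0^1\Big(\frac1{\lambda(t)}-\frac1{1-t}\Big)dt .$$
Define
$$\mathcal G(\alpha,\kappa)=\inf_{\mu\in\mathcal M}\mathcal P(\mu),\qquad \alpha_c(\kappa)=\sup\{\alpha:\mathcal G(\alpha,\kappa)>-\infty\}.$$
Lemma 7 shows that $0<\alpha_c(\kappa)<\infty$ and that the infimum is attained when $\alpha<\alpha_c(\kappa)$. We call any minimizer a *Parisi measure*. It is *FRSB* if its support contains a nondegenerate interval.

El Alaoui and Sellke [5] designed an efficient algorithm that satisfies the constraints with a vector of norm about $\sqrt{\bar qN}$. They assume that the support of a Parisi measure is an interval, a property known as *no overlap gap*. They also expect that $\bar q\to1$ at the threshold, which is needed for their output to approach the sphere.

### 1.2. Main results

Our first result holds at every negative margin.

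**Theorem 1.** *For every $\kappa<0$ there is $q_\kappa<1$ such that every Parisi measure $\mu$ with $\bar q>q_\kappa$ satisfies*
$$[q_\kappa,\bar q]\subseteq\operatorname{supp}\mu .$$
*Moreover, $\bar q\to1$ as $\alpha\uparrow\alpha_c(\kappa)$, uniformly over Parisi measures. Hence there is $\eta_\kappa>0$ such that, for $\alpha_c(\kappa)-\eta_\kappa<\alpha<\alpha_c(\kappa)$, every Parisi measure has $\bar q>q_\kappa$ and is FRSB.*

For small margins we exclude all gaps, at all densities.

**Theorem 2.** *There is $\kappa_0>0$ such that, for $-\kappa_0<\kappa<0$ and $0<\alpha<\alpha_c(\kappa)$, every Parisi measure has support $[\underline q,\bar q]$, where $0<\underline q\le\bar q<1$.*

**Corollary 3.** *If $-\kappa_0<\kappa<0$ and $\alpha_c(\kappa)-\eta_\kappa<\alpha<\alpha_c(\kappa)$, every Parisi measure has the form*
$$c_-\delta_{\underline q}+\nu+c_+\delta_{\bar q}.$$
*Here $\underline q<\bar q$, $c_\pm>0$, and $\nu$ has full support and a smooth density on $(\underline q,\bar q)$.*

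These statements have the following consequence for the random problem.

**Theorem 4.** *Let $-\kappa_0<\kappa<0$. The following hold with probability tending to one as $N\to\infty$.*

1. *If $\alpha>\alpha_c(\kappa)$, then $\Sigma_N(\kappa)$ is empty. This part holds for every $\kappa<0$.*
2. *If $\alpha<\alpha_c(\kappa)$, a polynomial-time algorithm outputs a point of $\Sigma_N(\kappa)$.*

As in [5], the algorithm may use finitely many constants and scalar functions that depend on $(\alpha,\kappa)$ but not on $N$.

### 1.3. Earlier related works

For $\kappa\ge0$, Gardner [8] predicted the threshold $1/\mathbb E(\kappa+Z)_+^2$, and Shcherbina and Tirozzi [18] proved her formula. For $\kappa<0$, Stojnic [19] obtained upper bounds that improve on this expression. Montanari, Zhong and Zhou [14] gave upper and lower bounds that agree to leading order as $\kappa\to-\infty$, and analyzed a linear programming algorithm. The algorithm in Theorem 4 is that of [5]. Our contribution to it is to prove its hypothesis and the limit $\bar q\to1$.

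We also recall 2026 announcements by OpenAI, which we have not been able to consult, on the free energy of perceptrons with bounded potentials and on the threshold and jamming exponents at $\kappa=-1$. We do not use them. Part 1 of Theorem 4 follows from a method of Mourrat [15]. We include it to show that part 2 is optimal, and claim no priority for it.

For the Sherrington–Kirkpatrick (SK) model, Auffinger and Chen [2] established basic properties of the Parisi measure, and Zhou [20] proved FRSB just below the critical temperature. Lopatto extended this to all low temperatures [12] and to nonzero field [13]. H.-B. Chen [4] treated zero temperature, and Zhou [21] treated the Ising pure $p$-spin models. These works concern the even terminal condition $\log\cosh x$ or its limit $|x|$. The terminal condition in (1) is one-sided and concave, and it becomes singular as $\bar q\to1$.

### 1.4. More discussion about the FRSB phase of the perceptron

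The phase diagram predicted in [7] has two regimes. For small $|\kappa|$, the model passes directly from replica symmetry to FRSB as $\alpha$ grows. For large $|\kappa|$, a one-step phase comes in between. In both regimes the threshold is approached through an FRSB phase, and this is what Theorem 1 proves.

The numerical solution in [1] shows an overlap gap at sufficiently negative margins. So some restriction on $\kappa$ in Theorem 2 should be necessary. Our $\kappa_0$ is very small, and we have not tried to optimize it. We do not prove that the Parisi measure is unique, or that it is the limiting law of the overlap. Theorem 4 needs neither fact.

### 1.5. Proof ideas

We start from the idea of Zhou [20]. At the endpoints of a gap in the support, optimality fixes the values of a function $\Gamma$ and bounds its slopes. So the trapezoid rule cannot overestimate the integral of $\Gamma'$ over the gap. Zhou reaches a contradiction for short gaps by showing that $\Gamma'''>0$, which holds because $\Gamma'''$ is a sum of squares at the origin.

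For the perceptron, the optimality conditions take the same form in the clock $\tau(t)=\int_0^t\lambda^{-2}$. We need the third derivative in this clock near $t=1$, where the measure is not close to any explicit one. We show that, after integration by parts, it is a sum of squares plus a remainder. Shape properties of the PDE solution and of the law of its diffusion control the remainder. The use of such a pair of properties follows Lopatto [12], although the properties and the identity are different here.

Two more ingredients are needed. An exact identity, (9) below, excludes the gaps that begin far from $1$. It is a variational counterpart of the relation between pressure and the spherical Lagrange multiplier in the physics of jamming. Finally, a truncation inequality for $\mathcal P$ gives both the existence of minimizers and the limit $\bar q\to1$.

## 2. Proof of Theorems 1 and 2

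### 2.1. Properties of Parisi measures

The results stated here are proved in §2.4 and §2.5. Let $\mathcal E=-\mathcal N'/\mathcal N$. We use the classical facts (see [17])
$$\mathcal E'=\mathcal E(\mathcal E-x)\in(0,1),\qquad \mathcal E''>0,\qquad x_+<\mathcal E(x)\le1+x_+,$$
and $\mathcal E(x)\le x+1/x$ for $x>0$. For $\mu\in\mathcal M$, put
$$v=-\Phi_\mu,\qquad \psi=\lambda v_x,\qquad \chi=\psi_x,\qquad a=\frac m\lambda .$$
The function $a$ is nondecreasing, and $0\le a(t)\le1/(1-t)$. Off the support, $a'=a^2$. Equation (1) becomes
$$\psi_t+\tfrac12\psi_{xx}+a\psi(1-\chi)=0. \tag{2}$$

**Lemma 5.** *For $\mu\in\mathcal M$ we have $0<\chi<1$ and $0\le\psi\chi_x\le\chi^2$. Also $\lambda v=\int_{-\infty}^x\psi$, and*
$$\mathbb E\big(x+\sqrt{1-t}\,Z\big)_+\le\psi(t,x)\le\sqrt{1-t}\ \mathcal E\Big(\frac x{\sqrt{1-t}}\Big). \tag{3}$$
*For $\mu,\tilde\mu\in\mathcal M_Q$ and $t\le Q$, every $x$-derivative of $\chi$ is bounded, and*
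$$|\tilde\psi-\psi|\le K_Q(1+|x|)\|\tilde m-m\|_{L^1}.$$
*If $\tilde a\ge a$, then $\tilde\psi\ge\psi$.*

Integrating (3) gives
$$0\le m(t)v(t,x)\le-\log\mathcal N\big(x/\sqrt{1-t}\big). \tag{4}$$

Let $W$ be a Brownian motion, and let
$$dX_t=-a(t)\psi(t,X_t)\,dt+dW_t,\qquad X_0=\kappa .$$
Inside expectations and stochastic differentials, functions are evaluated at $(t,X_t)$. Itô's formula gives
$$\begin{aligned}
dv_x&=v_{xx}\,dW, & dv_{xx}&=mv_{xx}^2\,dt+v_{xxx}\,dW,\\
d\chi&=-a\chi(1-\chi)\,dt+\chi_x\,dW,\qquad & d\chi_x&=-a(1-3\chi)\chi_x\,dt+\chi_{xx}\,dW.
\end{aligned} \tag{5}$$
Write $p_t$ for the centered Gaussian density of variance $t$.

**Lemma 6.** *For $0<t<1$, the density of $X_t$ is*
$$\rho_t(x)=p_t(x-\kappa)\,e^{-m(t)v(t,x)}J_t(x),$$
*where $J_t\ge1$ is nondecreasing and log-convex. In particular,*
$$\rho_t(x)\ge p_t(x-\kappa)\,\mathcal N\big(x/\sqrt{1-t}\big). \tag{6}$$
*If $0\le q<t$ and $\mu((q,t))=0$, then $\rho_t$ is smooth and $\rho_t\le4/(t-q)$.*

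**Lemma 7.** *The function $\alpha_c$ is positive, finite and continuous on $(-\infty,0)$. Parisi measures exist for $\alpha<\alpha_c(\kappa)$, and $\bar q\to1$ uniformly over them as $\alpha\uparrow\alpha_c(\kappa)$.*

Next define
$$\Gamma(t)=\mathbb Ev_x^2,\qquad \Lambda(t)=\mathbb E\chi^2,\qquad \tau(t)=\int_0^t\lambda^{-2},\qquad D=\alpha\Gamma-\tau .$$
By (5),
$$\frac{d\Gamma}{d\tau}=\Lambda,\qquad D'=\frac{\alpha\Lambda-1}{\lambda^2}. \tag{7}$$

**Theorem 8.** *Let $\mu$ be a Parisi measure. Every point of its support maximizes $t\mapsto\int_0^tD$ on $[0,1)$. Moreover $\underline q>0$, and*
$$\alpha\Gamma=\tau,\qquad \alpha\Lambda\le1\qquad\text{on }\operatorname{supp}\mu. \tag{8}$$
*At every $t\in[0,1)$,*
$$\alpha\,\mathbb E\chi=1-\lambda+\alpha|\kappa|\,\mathbb E\psi+\lambda mD. \tag{9}$$

The conditions (8) are the usual ones; compare [2, 5]. The next theorem is our main estimate. It does not assume that $\mu$ is a minimizer.

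**Theorem 9.** *For every $\kappa<0$ there is $q_1\in[1/2,1)$ with the following property. For every $\mu\in\mathcal M$, $\Lambda$ is a strictly convex function of $\tau$ on each interval of $(q_1,1)\setminus\operatorname{supp}\mu$. One value of $q_1$ works for all $\kappa\in[-1,0)$.*

In the clock $\tau$, the auxiliary function of [20] reads
$$G_\mu(s,t)=\frac{(\tau(t)-\tau(s))\,(\Lambda(s)+\Lambda(t))}{\Gamma(t)-\Gamma(s)}-2 .$$
The trapezoid rule strictly overestimates the integral of a strictly convex function. So (7) and Theorem 9 give the following.

**Corollary 10.** *If $q_1\le s<t<1$ and $\mu((s,t))=0$, then $G_\mu(s,t)>0$.*

### 2.2. Ruling out gaps

Let $\mu$ be a Parisi measure. Consider an interval $(q,q')$ with $\mu((q,q'))=0$, where $q'\in\operatorname{supp}\mu$ and $q\in\operatorname{supp}\mu\cup\{0\}$. We rule out three cases.

#### Case I: $q\ge q_1$

Both endpoints are in the support, so (8) gives $G_\mu(q,q')\le0$. This contradicts Corollary 10.

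#### Case II: $q<q_1$ and $q'$ is close to $1$

Suppose $q'\ge(1+q_1)/2$. We work at time $q'$ and set $\varepsilon=\sqrt{1-q'}$. By Lemma 6, $\rho_{q'}\le L:=8/(1-q_1)$. By (3), both $\int_{-\infty}^0\chi\,dx$ and $\int_0^\infty(1-\chi)\,dx$ are at most $\psi(q',0)\le\varepsilon$. Hence
$$\mathbb E\chi(1-\chi)\le2L\varepsilon .$$

For every $r>0$,
$$\mathbb E\chi\le\frac{\mathbb E\psi}r+L\int_{\{\psi\le r\}}\chi\,dx=\frac{\mathbb E\psi}r+Lr .$$
Optimizing in $r$ gives $\mathbb E\psi\ge(\mathbb E\chi)^2/(4L)$. Since $D(q')=0$ and $\lambda\le\varepsilon^2\le1/2$, identity (9) gives $\alpha\mathbb E\chi\ge1/2$. Using (9) again, together with $\alpha\Lambda\le1$, we find
$$\frac{|\kappa|}{16L\alpha_c}\le\alpha|\kappa|\,\mathbb E\psi=\alpha\mathbb E\chi-1+\lambda\le\alpha\,\mathbb E\chi(1-\chi)+\varepsilon^2\le2L\alpha_c\varepsilon+\varepsilon^2 .$$
So $\varepsilon$ is bounded below in terms of $\kappa$ alone.

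Cases I and II show that there is $q_\kappa\in(q_1,1)$ such that every interval as above has $q'\le q_\kappa$. A point of $[q_\kappa,\bar q]$ outside the support would lie in such an interval with $q'>q_\kappa$. Together with Lemma 7, this proves Theorem 1. ∎

#### Case III: $q\in\operatorname{supp}\mu$ and $|\kappa|$ is small

Let $\kappa\in[-1,0)$, so that $q_1$ is an absolute constant. By Theorem 8, $D(q)=D(q')=0$ and $\int_q^{q'}D=0$. Thus $D$ attains its minimum over $[q,q']$ at an interior point $s$, where
$$D(s)\le0,\qquad \alpha\Lambda(s)=1.$$
With (8) at $q'$, this gives $G_\mu(s,q')\le0$. Corollary 10 then forces $s<q_1$.

We now work at time $s$. Since $X_s\le W_s$ and $\psi\le1+x_+$, we have $\mathbb E\psi\le2$. By (9),
$$\mathbb E\chi(1-\chi)=\mathbb E\chi-\frac1\alpha\le|\kappa|\,\mathbb E\psi\le2|\kappa| . \tag{10}$$

To bound the left side from below, let $c_1=\mathbb E(-2+\sqrt{1-q_1}\,Z)_+$. Choose $L>2$ such that $\mathcal E(-L)$ and $1/L$ are at most $c_1/2$. By (3),
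$$\psi(s,0)\ge\psi(s,-2)\ge c_1,\qquad \psi(s,-L)\le\frac{c_1}2,\qquad \psi(s,L)-L\le\frac{c_1}2 .$$
Since $\psi$ is convex in $x$, both $\chi$ and $1-\chi$ are at least $c_1/(2L)$ on $[-2,0]$. By (6),
$$\mathbb P(-2\le X_s\le0)\ge\tfrac12\mathbb P(-1\le Z\le0)\ge\tfrac16 .$$
So (10) implies $|\kappa|\ge\kappa_0:=c_1^2/(48L^2)$. For $|\kappa|<\kappa_0$ there is therefore no gap between two points of the support. This proves Theorem 2. ∎

### 2.3. Proof of Corollary 3

By Theorems 1 and 2, the support is $[\underline q,\bar q]$, with $\underline q<\bar q$ and $\bar q>q_1$. On this interval $D=0$, so $\alpha\Lambda=1$. By (5), the right derivative of $\Lambda$ is
$$\Lambda'=\mathbb E\big[\chi_x^2-2a\chi^2(1-\chi)\big]. \tag{11}$$
Therefore
$$a=\frac{\mathbb E\chi_x^2}{2\,\mathbb E\chi^2(1-\chi)}\qquad\text{on }[\underline q,\bar q). \tag{12}$$
The right side is continuous and positive. In particular, $\underline q$ is an atom.

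If $f$ is a polynomial in $\chi$ and its $x$-derivatives, Itô's formula gives $(\mathbb Ef)'=\mathbb Ef_0+a\,\mathbb Ef_1$ for two more such polynomials. By (12) and induction, $a$ is smooth on $(\underline q,\bar q)$. Since $\lambda'=-a\lambda$ and $m=a\lambda$, so is $m$.

If $\bar q$ were not an atom, (11) would give $\Lambda'(\bar q)=0$. Theorem 9 would then give $\alpha\Lambda>1$, and hence $D>0$, on $(\bar q,1)$. This is impossible because $\bar q$ maximizes $\int_0^tD$. ∎

### 2.4. Proof of Theorems 8 and 9

**Proof of Theorem 9.** Fix $t\in[1/2,1)$ outside the support. By (5),
$$\begin{aligned}
(\mathbb E\chi_x^2)'&=\mathbb E\big[\chi_{xx}^2-2a(1-3\chi)\chi_x^2\big],\\
(\mathbb E\chi^2(1-\chi))'&=\mathbb E\big[(1-3\chi)\chi_x^2-a\chi^2(1-\chi)(2-3\chi)\big].
\end{aligned}$$
Differentiating (11) and using $a'=a^2$, we obtain
$$\lambda^{-4}\frac{d^2\Lambda}{d\tau^2}=\Lambda''-2a\Lambda'=\mathbb E\big[\chi_{xx}^2+6a(2\chi-1)\chi_x^2+6a^2\chi^2(1-\chi)^2\big]. \tag{13}$$
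The middle term is negative where $\chi<1/2$. We absorb it by an integration by parts.

*Step 1: a sum of squares.* Write $\rho=\rho_t$ and
$$w=\frac{\chi_x}\chi,\qquad z=\frac{\chi_{xx}}\chi,\qquad c=a\chi,\qquad e=a(1-\chi),\qquad U=-\frac{\rho_x}\rho .$$
The right side of (13) is $\mathbb E[\chi^2\mathcal L]$, where
$$\mathcal L=z^2+6(c-e)w^2+6e^2 .$$
Let $\mathcal Df=(\rho\chi^2f)_x/(\rho\chi^2)=f_x+(2w-U)f$. Since $w_x=z-w^2$ and $e_x=-cw$,
$$\begin{aligned}
\mathcal D(ew)&=e(z+w^2-wU)-cw^2,\\
\mathcal D(w^3)&=w^2(3z-w^2-wU),\\
\mathcal D(w^2U)&=2zwU-w^2U^2+w^2U_x .
\end{aligned}$$
Take $f=4ew-\frac13w^3-w^2U$. Expanding both sides shows that
$$\mathcal L+\mathcal Df=\Big(z-wU+2e-\frac{w^2}2\Big)^2+2e^2+\frac{w^4}{12}+w^2\Big(2c-\frac23wU-U_x\Big). \tag{14}$$

*Step 2: the remainder.* Lemma 6 gives
$$U\le a\psi+\frac{x-\kappa}t,\qquad U_x\le c+\frac1t .$$
Lemma 5 gives $0\le w\le\chi/\psi$. Thus $a\psi w\le c$, and $wx\le1$ because $\psi\ge x_+$. As $t\ge1/2$, we get $wU\le c+2+2|\kappa|w$. Hence
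$$2c-\frac23wU-U_x\ge-\frac{10}3-\frac43|\kappa|w\ge-\frac{w^2}{24}-K,\qquad K:=4+11\kappa^2 .$$
By (14),
$$\mathcal L+\mathcal Df\ge\frac{w^4}{24}-Kw^2. \tag{15}$$

We next check that $\rho\chi^2f$ is integrable. Since $\chi\ge0$, Taylor's formula gives $\chi_x^2\le2\|\chi_{xx}\|_\infty\chi$. So the first two terms of $\chi^2f$ are bounded. The upper bound on $U$ shows that the negative part of $\rho_x$ is integrable. Since $\rho$ is a density, the positive part is integrable too. This handles the third term.

It follows that $\rho\chi^2f$ tends to zero along some sequences going to $+\infty$ and $-\infty$. Integrate (15) against $\rho\chi^2$ between these points and pass to the limit. With $I=\mathbb E\chi_x^2$, the Cauchy–Schwarz inequality and $\chi\le1$ give $\mathbb E[\chi^2w^4]\ge I^2$. Therefore
$$\lambda^{-4}\frac{d^2\Lambda}{d\tau^2}\ge I\Big(\frac I{24}-K\Big). \tag{16}$$

*Step 3: $I$ is large near $t=1$.* Let $\varepsilon=\sqrt{1-t}$. The function $\psi$ is convex in $x$, with $\psi\ge x_+$ and $\psi(t,0)\le\varepsilon$. So $\chi(t,-4\varepsilon)\le1/4$ and $\chi(t,4\varepsilon)\ge3/4$. Hence
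$$\int_{-4\varepsilon}^{4\varepsilon}\chi_x^2\,dx\ge\frac1{32\varepsilon}.$$
By (6),
$$I\ge\frac{\mathcal N(4)\,e^{-(4+|\kappa|)^2}}{32\sqrt{2\pi(1-t)}} .$$
This exceeds $24K$ when $t$ is close to $1$, uniformly in $\mu$ and in bounded $\kappa$. The theorem now follows from (16). ∎

**Proof of Theorem 8.** For $\tilde\mu\in\mathcal M$, Itô's formula along $X$ gives
$$\Phi_{\tilde\mu}(0,\kappa)-\Phi_\mu(0,\kappa)=\frac12\,\mathbb E\int_0^1\big[(\tilde m-m)\tilde v_x^2+m(\tilde v_x-v_x)^2\big]dt .$$
By the Lipschitz bound of Lemma 5, it follows that
$$\frac d{d\theta}\Big|_{\theta=0+}\Phi_{\mu+\theta(\tilde\mu-\mu)}(0,\kappa)=\frac12\int_0^1(\tilde m-m)\Gamma\,dt. \tag{17}$$
The corresponding derivative of $S$ is $-\frac12\int(\tilde m-m)\tau\,dt$. Put $F(t)=\int_0^tD$. Minimality gives
$$0\le\int_0^1(\tilde m-m)D\,dt=\int F\,d\mu-\int F\,d\tilde\mu .$$
Taking $\tilde\mu=\delta_t$ shows that the support consists of maximizers of $F$. Since $D(0)>0$, the origin is not one of them. The conditions $F'=0$ and $F''\le0$ are (8).

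To prove (9), set $\zeta=\alpha\mathbb Ev_{xx}-1/\lambda$. By (5), $\zeta'=mD'$. Since $D$ vanishes on the support, integration by parts gives
$$\zeta(t)=\zeta(0)+m(t)D(t). \tag{18}$$
Consequently,
$$\big(\alpha\,\mathbb E[Xv_x]\big)'=\alpha\mathbb Ev_{xx}-\alpha m\Gamma=\zeta(0)+\frac1\lambda-m\tau=\zeta(0)+(\lambda\tau)' .$$
At time $\bar q$ we therefore have
$$\alpha\,\mathbb E[Xv_x]=\alpha\kappa\,v_x(0,\kappa)+\bar q\,\zeta(0)+(1-\bar q)\tau(\bar q).$$

At the same time, the relation $\mathcal E'=\mathcal E(\mathcal E-x)$ reads $xv_x=(1-\bar q)(v_x^2-v_{xx})$. By (8) and (18),
$$\alpha\,\mathbb E[Xv_x]=(1-\bar q)\tau(\bar q)-(1-\bar q)\zeta(0)-1 .$$
Comparing the two expressions gives $\zeta(0)=\alpha|\kappa|v_x(0,\kappa)-1$. Since $v_x$ is a martingale along $X$, we have $\lambda(t)v_x(0,\kappa)=\mathbb E\psi$. Multiplying (18) by $\lambda$ gives (9). ∎

### 2.5. Proof of Lemmas 5, 6 and 7

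**Proof of Lemma 5.** First let $\mu\in\mathcal M_Q$ have finite support. On an interval where $m$ is constant, $e^{-mv}$ solves the backward heat equation, and $v$ itself does if $m=0$. Going backward from $Q$, the function $v$ stays nondecreasing, vanishes at $-\infty$, and stays convex by Prékopa's theorem. Its derivatives of order at least two are bounded. Indeed, they are sums of means of bounded functions and higher joint cumulants of Lipschitz functions under a uniformly log-concave law.

Let $\mathcal A=\partial_t+\frac12\partial_x^2-a\psi\partial_x$. Differentiating (2) gives
$$\mathcal A\chi=-a\chi(1-\chi),\qquad \mathcal A\chi_x=-a(1-3\chi)\chi_x .$$
Thus $\chi$, $1-\chi$ and $\chi_x$ solve linear homogeneous equations with nonnegative data at time $Q$. By the Feynman–Kac formula they are nonnegative. Further differentiation bounds each $\partial_x^k\chi$ in terms of $k$ and $Q$ only.

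For two measures,
$$\big(\mathcal A+a(1-\tilde\chi)\big)(\tilde\psi-\psi)=-(\tilde a-a)\,\tilde\psi\,(1-\tilde\chi).$$
The Feynman–Kac formula gives both the comparison statement and the Lipschitz bound. Comparison with $\delta_0$, for which $a=1/(1-t)$, is the upper bound in (3). The lower bound follows from $\psi_t+\frac12\psi_{xx}\le0$ and from $\psi\ge x_+$ for $t\in[Q,1)$.

The inequality $\psi\chi_x\le\chi^2$ says that $\eta=-(\log\psi)_{xx}$ is nonnegative. At time $Q$, $\eta=(1-\chi)/(1-Q)$ is nonnegative and bounded. Suppose the same holds at the right end of an interval where $m$ is constant. On that interval $v_xe^{-mv}$ solves the backward heat equation. Gaussian convolution preserves the bounds $0\le-(\log f)''\le C$, by Prékopa's theorem and Hölder's inequality. Hence $\eta$ is bounded on the interval. With $h=\chi/\psi$, equation (2) gives
$$\eta_t+\tfrac12\eta_{xx}+(h-a\psi)\eta_x-(\eta+3a\chi)\eta=-a\psi h^3\le0 .$$
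The drift is Lipschitz and the zeroth-order coefficient is bounded. So $\eta\ge0$ by the maximum principle, and we continue by induction.

For general $\mu$, approximate by finitely supported measures. The estimates above give locally uniform convergence of $v$ and all its $x$-derivatives to the solution of (1). All the inequalities, and the identities (5), pass to the limit. Finally, $\psi$ and $\psi-x$ are positive and convex, and they vanish at $-\infty$ and $+\infty$ respectively. Hence $0<\chi<1$. ∎

**Proof of Lemma 6.** Let $Y=\kappa+W$. By Girsanov's theorem and (1), the law of $X$ on $[0,t]$ has density
$$\exp\Big(-\int_0^tm(s)\,dv(s,Y_s)\Big)=\exp\Big(-m(t)v(t,Y_t)+\int_{[0,t]}v(s,Y_s)\,\mu(ds)\Big)$$
with respect to that of $Y$; compare [2]. This gives the stated formula with
$$J_t(x)=\mathbb E\exp\int_{[0,t]}v\Big(s,\ \kappa+\frac st(x-\kappa)+W_s-\frac stW_t\Big)\mu(ds).$$
The exponent is nonnegative, nondecreasing and convex in $x$. The properties of $J_t$ follow, using Hölder's inequality for log-convexity. Then (4) gives (6).

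Now suppose $\mu((q,t))=0$. Put $\delta=t-q$ and $m=m(q)$. The transition density from $(q,y)$ to $(t,x)$ is
$$k(y,x)=\frac{p_\delta(x-y)\,e^{-mv(t,x)}}{\mathbb E\,e^{-mv(t,y+\sqrt\delta Z)}} .$$
So $\rho_te^{mv}$ is an everywhere finite Gaussian convolution, and it is smooth.

The denominator is at least $e^{-mv(t,x_+)}\mathcal N((y-x_+)/\sqrt\delta)$. For $x\ge0$ this gives $k\le\delta^{-1/2}\mathcal E(y_+/\sqrt\delta)$. For $x<0$ we obtain twice this bound, because $p_\delta(x-y)\le p_\delta(y_+)$ and $e^{mv(t,0)}\le2$ by (4). Hence
$$k(y,x)\le2\delta^{-1/2}\big(1+y_+\delta^{-1/2}\big).$$
Since $\mathbb E(X_q)_+\le1$, we conclude that $\rho_t\le4/\delta$. ∎

**Proof of Lemma 7.** By (3),
$$\frac{\mathbb E(\kappa+Z)_+^2}{2\lambda(0)}\le v(0,\kappa)\le\frac{\log2}{\lambda(0)} . \tag{19}$$
Taking $\mu=\delta_q$ with $q\to1$ shows that $\alpha_c\le1/\mathbb E(\kappa+Z)_+^2$. Restricting the integral in $S$ to $[0,1-\lambda(0)]$ gives $2S\ge1/\lambda(0)-1+\log\lambda(0)$. So $\alpha_c\ge1/(2\log2)$. Also,
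$$0\le\partial_x\log v(0,x)\le\frac{2\mathcal E(x)}{\mathbb E(x+Z)_+^2}$$
uniformly in $\mu$. Hence $\log\alpha_c$ is locally Lipschitz.

Given $\mu\in\mathcal M$ and $Q<1$, set $L=(1-Q)/\lambda(Q)\ge1$. Define $\tilde\mu\in\mathcal M_Q$ by $\tilde m=Lm$ on $[0,Q)$. This is possible because $Lm(Q)\le1$. Then $\tilde\lambda=L\lambda$ and $\tilde a=a$ on $[0,Q)$, while $\tilde a=1/(1-t)\ge a$ on $[Q,1)$. By Lemma 5, $\tilde v(0,\kappa)\ge v(0,\kappa)/L$. Moreover,
$$2S(\tilde\mu)=\int_0^Q\Big(\frac1{L\lambda}-\frac1{1-t}\Big)dt\le\frac{2S(\mu)}L+\Big(1-\frac1L\Big)\log(1-Q).$$
Thus $\mathcal P(\tilde\mu)$ is at most a convex combination of $\mathcal P(\mu)$ and $\frac12\log(1-Q)$. By Lemma 5, $\mathcal P$ is continuous on the compact set $\mathcal M_Q$. We obtain the truncation inequality
$$\min_{\mathcal M_Q}\mathcal P\le\max\Big\{\mathcal G(\alpha,\kappa),\ \tfrac12\log(1-Q)\Big\}. \tag{20}$$

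If $\alpha<\alpha_c$, taking $Q$ close to $1$ shows that the infimum is attained. If $\alpha>\alpha_c$, the right side of (20) equals $\frac12\log(1-Q)$. The left side is continuous in $\alpha$ by (19). Therefore $\limsup_{\alpha\uparrow\alpha_c}\mathcal G\le\frac12\log(1-Q)$ for every $Q$, so $\mathcal G\to-\infty$. Since $\mathcal P(\mu)\ge-\alpha\log2/(1-\bar q)$ by (19), this forces $\bar q\to1$. ∎

## 3. Proof of Theorem 4

### 3.1. Reduction to two propositions

Let $A$ be the matrix with rows $g_i/\sqrt N$, and let $d\sigma$ be the uniform probability measure on the sphere $|\sigma|^2=N$. Let $u$ be a smooth bounded function with bounded derivatives. For a probability measure $\nu$ on $[0,1]$, let $\Psi(\nu)$ be the value at $(0,0)$ of the solution of the PDE in (1) with terminal condition $u$ at $t=1$. Put
$$Z_N=\int\exp\Big(\sum_{i\le M}u\big(-(A\sigma)_i\big)\Big)d\sigma .$$

**Proposition 11.** *For every finitely supported $\mu\in\mathcal M$,*
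$$\limsup_{N\to\infty}\frac1N\mathbb E\log Z_N\le\alpha\Psi(\mu)+S(\mu).$$

**Proposition 12** (El Alaoui and Sellke [5]). *Suppose a Parisi measure has support $[\underline q,\bar q]$ with $\underline q<\bar q$. For every $\varepsilon>0$, a polynomial-time algorithm returns $\sigma$ such that, with probability tending to one, $|\sigma|^2\ge(\bar q-\varepsilon)N$ and $(A\sigma)_i\ge\kappa-\varepsilon$ for all $i$.*

We prove both below, the second in order to have it in exactly this form.

**Proof of Theorem 4.** *Part 2.* By Lemma 7, choose $\kappa'\in(\kappa,0)$ with $\alpha_c(\kappa')>\alpha$. By Theorems 1 and 2, choose $\alpha'\in(\alpha,\alpha_c(\kappa'))$ at which the support is a nondegenerate interval and $\bar q>(\kappa'/\kappa)^2$. Add independent constraints to reach density $\alpha'$, apply Proposition 12 at margin $\kappa'$, and rescale the output to the sphere. Its margin is at least $(\kappa'-\varepsilon)/\sqrt{\bar q-\varepsilon}$, which exceeds $\kappa$ for small $\varepsilon$.

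*Part 1.* Choose $\kappa'=\kappa-2\delta<\kappa$ with $\alpha>\alpha_c(\kappa')$. With probability tending to one, $|g_i|\le2\sqrt N$ for all $i$. On this event, suppose $\sigma_0\in\Sigma_N(\kappa)$. By Šidák's inequality for symmetric slabs, the set
$$B=\{y:\ |g_i\cdot y|\le|g_i|\text{ for all }i,\ \ 0\le\sigma_0\cdot y\le\sqrt N\}$$
has standard Gaussian measure at least $2^{-M-2}$.

For $y\in B$, the point $x=\sigma_0+\delta y$ satisfies $|x|\ge\sqrt N$ and $g_i\cdot x\ge\kappa'|x|$. So the cone over $\Sigma_N(\kappa')$ contains $\sigma_0/\delta+B$, whose Gaussian measure is at least $2^{-M-2}e^{-N/(2\delta^2)-\sqrt N/\delta}$. Therefore $\Sigma_N(\kappa')$ has volume at least $e^{-KN}$, with $K=K(\alpha,\delta)$. In particular, $Z_N\ge e^{-KN}$ for every $u$ that vanishes on $(-\infty,-\kappa']$.

Since $\mathcal G(\alpha,\kappa')=-\infty$, some finitely supported $\mu$ has $\alpha\Phi_\mu(0,\kappa')+S(\mu)<-K-2$. As such functions $u$ decrease to $\log\mathbf 1_{(-\infty,-\kappa']}$, the value $\Psi(\mu)$ decreases to $\Phi_\mu(0,\kappa')$ by monotone convergence. Fix $u$ with $\alpha\Psi(\mu)+S(\mu)<-K-1$. Proposition 11 and the bounded differences inequality give $\mathbb P(Z_N\ge e^{-KN})\to0$. ∎

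### 3.2. Proof of Proposition 11

Following [15], we add a cascade field and a small perturbation, and we work at a maximum over their parameters. The facts used about Ruelle cascades are in [16, Chapters 2–4].

Write $\mu=\sum_{l=0}^k\omega_l\delta_{r_l}$, where $r_0<\dots<r_k<1$ and $\omega_l>0$. Set
$$\zeta_l=\sum_{j<l}\omega_j,\qquad d_l=\sum_{j\ge l}\omega_jr_j .$$
Let $(\pi_\gamma)_{\gamma\in\mathbb N^k}$ be the cascade weights with parameters $\zeta_1,\dots,\zeta_k$. Attach independent standard Gaussian vectors $z_{\gamma|l}\in\mathbb R^N$ to the vertices of the tree. For $p\ge1$, let $h_p$ be independent centered Gaussian fields with covariance $R_{1,2}^p$, where $R_{1,2}=\sigma^1\cdot\sigma^2/N$. Put $s_N=N^{2/5}$.

For $\theta\in[0,\alpha]$, let $M_\theta$ be Poisson with mean $\theta N$. For $y\in[0,\infty)^{k+1}$ and $x\in[0,2]^{\mathbb N}$, define
$$H(\sigma,\gamma)=\sum_{i\le M_\theta}u\Big(-\frac{g_i\cdot\sigma}{\sqrt N}\Big)+\sum_{l=0}^k\sqrt{y_l}\,z_{\gamma|l}\cdot\sigma+s_N\sum_{p\ge1}2^{-p}x_ph_p(\sigma).$$
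Write $\langle\cdot\rangle$ for the Gibbs average and $|y|_1=\sum_ly_l$. Set
$$\begin{aligned}
F(\theta,y,x)&=\frac1N\mathbb E\log\sum_\gamma\pi_\gamma\int e^{H}d\sigma-\frac{|y|_1}2,\\
\Theta_N(\theta)&=\sup_{y,x}\Big\{F(\theta,y,x)+\frac{y\cdot d}2-\sum_p2^{-p}(x_p-1)^2\Big\}.
\end{aligned}$$
The perturbation and the Poisson number of constraints change the free energy by $o(1)$. So $N^{-1}\mathbb E\log Z_N\le\Theta_N(\alpha)+o(1)$.

*Step 1: the value at $\theta=0$.* We claim that
$$F(0,y,0)+\tfrac12y\cdot d\le S(\mu)+O\big((|y|_1+\log N)/N\big). \tag{21}$$
For $b\ge1$ and a standard Gaussian vector $g$, restrict $\mathbb E\exp(h\cdot g-(b-1)|g|^2/2)$ to the shell $N\le|g|^2\le N+1$. This gives
$$\log\int e^{h\cdot\sigma}d\sigma\le\frac{|h|^2}{2b}+\frac N2(b-1-\log b)+O(b+\log N).$$
Put $b_{k+1}=b$ and $b_l=b_{l+1}-\zeta_ly_l$. If $b_1>0$, the cascade recursion yields
$$2F(0,y,0)\le b-1-|y|_1+\Big[\frac{y_0}{b_1}+\sum_{l=1}^k\frac1{\zeta_l}\log\frac{b_{l+1}}{b_l}-\log b\Big]+O\Big(\frac{b+\log N}N\Big). \tag{22}$$

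Let $\tilde r_l=\sum_{j\le l}y_j/(b_jb_{j+1})$ and $\tilde r_{-1}=0$. By the intermediate value theorem, choose $b\in[1,1+2|y|_1]$ with $b_1>0$ and $\tilde r_k+1/b=1$. For $\tilde\mu=\sum_l\omega_l\delta_{\tilde r_l}$ we then have
$$\tilde\lambda(\tilde r_l)=\frac1{b_{l+1}},\qquad \int_{\tilde r_{l-1}}^{\tilde r_l}\tilde\lambda^{-2}=y_l .$$
The bracket in (22) equals $2S(\tilde\mu)$. On $(\tilde r_{l-1},\tilde r_l)$ we have $(t/\tilde\lambda)'=(1-\tilde d_l)\tilde\lambda^{-2}$. Integrating gives $b-1=|y|_1-y\cdot\tilde d$. So the main term in (22) is $2S(\tilde\mu)-y\cdot\tilde d$.

Since $\lambda(t)=\sum_l\omega_l(1-\max(t,r_l))$, the function $2S$ is convex in $(r_l)$, with partial derivatives $\omega_l\tau(r_l)$. Hence $2S(\mu)\ge2S(\tilde\mu)+y\cdot(d-\tilde d)$, which proves (21).

Applying (21) with all atoms moved slightly to the right shows that the expression defining $\Theta_N$ is at most $C-c|y|_1$ for large $N$. So its supremum is attained, with $|y|_1$ bounded uniformly in $N$ and $\theta$. In particular, $\Theta_N(0)\le S(\mu)+o(1)$.

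*Step 2: the overlap at a maximizer.* Fix $\theta$ and a maximizer $(y,x)$. Let $E_l$ be the event that $\gamma^1|l=\gamma^2|l$. Gaussian integration by parts gives $\partial_{y_l}F=-\frac12\mathbb E\langle R_{1,2}\mathbf 1_{E_l}\rangle$. Thus $\mathbb E\langle R_{1,2}\mathbf 1_{E_l}\rangle\ge d_l$. The invariance property of the cascade gives $\mathbb E\langle\mathbf 1_{E_l}\rangle=1-\zeta_l$. Therefore, for $t\in[0,1]$,
$$\mathbb E\langle(R_{1,2}-t)_+\rangle\ge\max_l\big(d_l-t(1-\zeta_l)\big)_+=\int(r-t)_+\,\mu(dr). \tag{23}$$

Next, $|\partial_{x_p}F|\le4^{1-p}s_N^2/N$, so $x_p=1+o(1)$. By convexity and maximality, the second difference of $F$ in $x_p$ with step $\delta\le1/2$ lies in $[0,2\delta^2]$. In particular,
$$\mathbb E\big\langle(h_p-\langle h_p\rangle)^2\big\rangle\le C_pN/s_N^2 .$$

The logarithm of the partition function has variance $O(N)$. To see this, condition on the constraints, the fields $h_p$ and the vector at the root. The conditional variance is bounded in terms of $(\zeta_l)$, by the invariance property. The conditional mean is given by the cascade recursion. It is $O(\sqrt N)$-Lipschitz in the Gaussian fields, and it changes by at most $\|u\|_\infty$ when a constraint is added. The Gaussian and Poisson Poincaré inequalities give the variance bound.

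Now compare the $x_p$-derivative of the convex random free energy with its difference quotients of step $N^{-1/4}$. This gives
$$\mathbb E\big|\langle h_p\rangle-\mathbb E\langle h_p\rangle\big|\le C_pN^{3/4}/s_N .$$
Altogether, $\mathbb E\langle|h_p-\mathbb E\langle h_p\rangle|\rangle=o(s_N)$ for every $p$. By Gaussian integration by parts, every subsequential limit of the overlap array satisfies the Ghirlanda–Guerra identities.

*Step 3: adding a constraint.* The function $\Theta_N$ is $\|u\|_\infty$-Lipschitz. Where it is differentiable,
$$\Theta_N'(\theta)=\mathbb E\log\big\langle e^{u(-g\cdot\sigma/\sqrt N)}\big\rangle,$$
where $g$ is a new Gaussian vector and the average is taken at a maximizer. Approximating the logarithm by polynomials shows that this is a continuous functional of the law of the overlap array.

An overlap array satisfying the Ghirlanda–Guerra identities is nonnegative, is determined by the law $\nu$ of $R_{1,2}$, and is a limit of cascade arrays [16, Chapter 2]. So along a convergent subsequence the functional tends to $\Psi(\nu)$.

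By (23), $\int_t^1(m_\nu-m_\mu)\le0$ for all $t$. Formula (17) also holds with terminal condition $u$. The function $\Gamma$ in it is nonnegative and nondecreasing, since it is the second moment of a martingale. Applying (17) along the segment from $\mu$ to $\nu$ gives $\Psi(\nu)\le\Psi(\mu)$.

Thus $\limsup_N\Theta_N'(\theta)\le\Psi(\mu)$ for almost every $\theta$. Fatou's lemma and Step 1 complete the proof. ∎

### 3.3. Proof of Proposition 12

We use state evolution for approximate message passing [3, 11], in its form with memory; see [5]. Let $f_k:\mathbb R^{k+1}\to\mathbb R$ be smooth Lipschitz functions, and write $F_k=f_k(H_0,\dots,H_k)$. Here $H_0\sim N(0,\delta)$ is independent of the centered Gaussian sequence $(H_k)_{k\ge1}$ defined by
$$\mathbb EH_{k+1}H_{l+1}=\alpha\,\mathbb EF_kF_l .$$
Start from a vector $h^0\in\mathbb R^M$ of independent copies of $H_0$, and iterate
$$s^{k+1}=A^{\mathsf T}f_k(h^0,\dots,h^k)-\alpha\sum_{j=1}^k\mathbb E[\partial_jf_k]\,s^j,\qquad h^{k+1}=As^{k+1}-f_k(h^0,\dots,h^k).$$
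State evolution says that, in probability, $s^k\cdot s^l/N\to\mathbb EH_kH_l$ and the empirical law of $(h^0,\dots,h^k)$ converges in $W_2$ to the law of $(H_0,\dots,H_k)$.

By Theorem 8, $\alpha\Lambda=1$ on $[\underline q,\bar q]$. Also $X_{\underline q}\sim N(\kappa,\underline q)$, and $\alpha\mathbb E\psi^2=\lambda^2\tau=\underline q$ at time $\underline q$.

*First stage.* Take $F_0=\sqrt{\underline q/\alpha}$ and $F_k=\psi(\underline q,\kappa-H_k)$ for $1\le k<\ell$. Then $\mathbb EH_k^2=\underline q$ for $1\le k\le\ell$. The covariances $\mathbb EH_kH_{k+1}$ are iterates of a single map of $[0,\underline q]$. By the Hermite expansion, this map is increasing and strictly convex. It fixes $\underline q$, with slope $\alpha\Lambda(\underline q)=1$. Hence $\mathbb E(H_\ell-H_{\ell-1})^2\to0$ as $\ell\to\infty$.

*Second stage.* Let $\delta=(\bar q-\underline q)/n$ and $t_j=\underline q+j\delta$. Put $\xi_0=H_0$ and $\xi_j=H_{\ell+j}$ for $j\ge1$. Define
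$$\hat X_0=\kappa-H_\ell,\qquad \hat X_{j+1}=\hat X_j-\delta\,a(t_j)\psi(t_j,\hat X_j)-\xi_j,\qquad F_{\ell+j}=-c_j\,\chi(t_j,\hat X_j)\,T(\xi_j).$$
Here $T$ is odd, smooth, bounded and Lipschitz, with $\mathbb E(T(H_0)-H_0)^2\le\delta^2$. The constant $c_j>0$ is chosen so that $\alpha\mathbb EF_{\ell+j}^2=\delta$.

By induction, $F_{\ell+j}$ is orthogonal to all earlier $F_k$. So the $\xi_j$ are independent $N(0,\delta)$ variables, independent of $H_1,\dots,H_\ell$. Thus $\hat X$ is the Euler scheme for $X$ with Brownian increments $-\xi_j$. Since $\alpha\Lambda=1$, we have $c_j\to1$ uniformly as $n\to\infty$.

Let $\sigma=\sum_{j=0}^ns^{\ell+j}$. Then $|\sigma|^2/N\to\bar q$. The empirical law of $\kappa-A\sigma$ converges to the law of
$$\hat X_0-F_{\ell-1}-\sum_{j<n}(\xi_{j+1}+F_{\ell+j}).$$
As $\ell,n\to\infty$, this converges in $W_2$ to the law of
$$X_{\underline q}-\psi(\underline q,X_{\underline q})+\int_{\underline q}^{\bar q}(1-\chi)\,dW=X_{\bar q}-\psi(\bar q,X_{\bar q})\le0 .$$
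The equality holds because $d\psi=-a\psi\,dt+\chi\,dW$, and the inequality follows from (3). So for any $\eta>0$ we can arrange that $|(\kappa-A\sigma)_+|\le\eta\sqrt N$ with probability tending to one.

*Rounding.* Project $\sigma$ onto the polyhedron $\{x:Ax\ge\kappa-\varepsilon\}$. This is a convex quadratic program. By duality, the distance moved is
$$\sup\big\{y\cdot(\kappa-\varepsilon-A\sigma):\ y\ge0,\ |A^{\mathsf T}y|\le1\big\}.$$
The objective is at most $\eta\sqrt N|y|-\varepsilon|y|_1$. So only vectors with $|y|_1\le(\eta/\varepsilon)\sqrt N|y|$ matter. If $\eta/\varepsilon$ is small, the unit vectors of this kind have Gaussian width at most $\sqrt N/4$. Gordon's theorem [9] then gives $|A^{\mathsf T}y|\ge|y|/2$ for all of them, with probability tending to one. The distance moved is therefore at most $2\eta\sqrt N$. Taking $\eta$ small completes the proof. ∎
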